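\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\sub}{\subseteq}
\newcommand{\gl}{\lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ind}{\operatorname{Ind}}

\title{A Nearly Exponential Lower Bound for Monotone Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
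We exhibit a monotone Boolean function of $n$ variables that is computable in polynomial time but requires monotone circuits of size
\[2^{n^{1-o(1)}}.\]
This follows from a lifting theorem for dag-like protocols whose index gadget has subpolynomial size. The proof is built on the minimum fragments of Park and Pham.
\end{abstract}
\maketitle

\section{Introduction}\label{sec.intro}

A function $f:\{0,1\}^n\to\{0,1\}$ is \textit{monotone} if $f(a)\le f(b)$ whenever $a\le b$ coordinatewise. A \textit{monotone circuit} is a Boolean circuit made of binary AND and OR gates, with no negations. Its \textit{size} is its number of nodes, inputs included. Every nonconstant monotone function has a monotone circuit of size $2^{O(n)}$, and counting shows that some need size $2^{\Omega(n)}$. It is a long-standing problem to find an \textit{explicit} function that comes close to this. We solve the problem up to a factor $n^{o(1)}$ in the exponent.

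\begin{theorem}\label{thm.main}
There is a polynomial-time computable sequence of monotone functions $f_n:\{0,1\}^n\to\{0,1\}$ such that, for all large $n$, every monotone circuit for $f_n$ has size at least
\[2^{\,n/2^{400\sqrt{\log n\log\log n}}}=2^{n^{1-o(1)}}.\]
\end{theorem}

\noindent The function is a simple one. Its input selects some of $n$ fixed linear equations over $\mathbb F_2$, each in three unknowns, and it outputs $1$ if the selected equations are inconsistent.

Superpolynomial lower bounds for monotone circuits begin with Razborov \cite{Razborov}. Work of Alon and Boppana \cite{AB}, Andreev \cite{Andreev}, and Harnik and Raz \cite{HR} led to the bound $2^{n^{1/3-o(1)}}$ for functions in NP. Cavalar, Kumar and Rossman \cite{CKR} raised this to $2^{n^{1/2-o(1)}}$, using the robust sunflowers of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}. For functions in P, the first bound of the form $2^{n^{c}}$ is due to Tardos \cite{Tardos}. G\"o\"os, Kamath, Robere and Sokolov \cite{GKRS} proved one for inconsistency of linear equations, and de Rezende and Vinyals \cite{dRV} reached $2^{n^{1/3-o(1)}}$. To our knowledge, $1/2$ for NP and $1/3$ for P are the best exponents previously obtained. Bounds $2^{\Omega(n)}$ are known for weaker models, such as monotone formulas \cite{PR}.

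We use the method of \textit{lifting}, which goes back to Raz and McKenzie \cite{RM} and was extended to circuits by Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS}. One takes a problem on $N$ bits and hides each bit in a block of $m$ bits, with a pointer to say which one counts. The function that results has about $Nm^3$ inputs, so everything depends on how small $m$ can be. In \cite{GGKS}, $m$ is a large power of $N$. Lovett, Meka, Mertz, Pitassi and Zhang \cite{LMMPZ} brought it down to $N^{1+\varepsilon}$ by means of the spread lemma of \cite{ALWZ}, and they highlight the problem of going substantially lower; see also Beame and Koroth \cite{BK}.

There is a clear obstacle. These arguments need a random set to contain a member of a spread family, with a failure probability small enough for a union bound over the whole circuit. But a random set misses an entire block with probability $2^{-O(m)}$. So the arguments stop working once the circuit is much larger than $2^m$. The strong bounds on failure probabilities of Campos and Cheng \cite{CC} do not apply here, as they exclude families with such cheap covers.

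We get around this with the \textit{minimum fragments} introduced by Park and Pham \cite{PP} in their proof of the Kahn--Kalai conjecture. We allow the random set to miss a few elements of the member it is supposed to contain. Two features of their argument are then decisive. First, the probability of missing $t$ elements is exponentially small in $t$, whatever the block size. Second, the missing elements can be taken inside a member chosen \textit{independently} of the random set. The second feature lets us exchange one choice of pointers for another while retaining exactly those pointers whose bits we have already checked.

Some further ingredients are borrowed. The descent through the circuit after discarding exceptional rows and columns is from \cite{GGKS}. Restoring spread by fixing a maximal set is from \cite{GLMWZ}. Describing a set by a member of a random list that avoids it is in the spirit of H\r{a}stad and Wigderson \cite{HW}. Our Lemma \ref{lem.proj} is a relative of the Sauer--Shelah lemma and of the unpredictability lemmas of \cite{MW,GRSS}. We also recall harmonic means being used for a related purpose in recent work of Korten on top-down lower bounds.

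\medskip\noindent\textbf{Reformulation.} We deduce Theorem \ref{thm.main} from a lifting theorem, Theorem \ref{thm.lift} below, which is proved in Section \ref{sec.proof}.

A \textit{search problem} is a relation $\Pi\sub\{0,1\}^N\times O$ in which every $z\in\{0,1\}^N$ has at least one \textit{solution} $o$ with $(z,o)\in\Pi$. For a partial assignment $\rho$ to the $N$ variables, $|\rho|$ is the number of assigned variables. We call $\rho$ a \textit{certificate} if all its extensions to $\{0,1\}^N$ have a common solution. A \textit{$w$-strategy} for $\Pi$ is a nonempty family $\cA$ of partial assignments, each of size at most $w$, such that
\begin{itemize}
\item $\cA$ is closed under restriction and contains no certificate;
\item if $\rho\in\cA$, $|\rho|<w$ and $i\in[N]$, then some extension of $\rho$ in $\cA$ assigns the $i$th variable.
\end{itemize}
Since a total assignment is a certificate, necessarily $w<N$.

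Let $E=[N]\times[m]$. Its elements are \textit{positions}, and the sets $\{i\}\times[m]$ are \textit{blocks}. A \textit{row} is a set $x\sub E$ with exactly one position in each block. A \textit{column} is a vector $y\in\{0,1\}^E$. Write $\Ind(x,y)\in\{0,1\}^N$ for the restriction of $y$ to $x$.

A \textit{rectangle-dag} for $\Pi\circ\Ind_m$ is a rooted directed acyclic graph with out-degrees at most $2$. Each node $v$ has a set $X_v$ of rows and a set $Y_v$ of columns, subject to the following conditions:
\begin{itemize}
\item the root has all rows and all columns;
\item if $v$ is not a leaf, then $X_v\times Y_v$ is covered by the sets $X_c\times Y_c$ of its children $c$;
\item if $v$ is a leaf, then the vectors $\Ind(x,y)$ with $x\in X_v$, $y\in Y_v$ have a common solution.
\end{itemize}

\begin{theorem}\label{thm.lift}
Let $N$ be sufficiently large, and suppose that
\begin{equation}\label{range}
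2^{100\sqrt{\log N\log\log N}}\le m\le N .
\end{equation}
If a search problem $\Pi$ on $N$ variables has a $w$-strategy with $w\ge 7\log^2N$, then every rectangle-dag for $\Pi\circ\Ind_m$ has at least $m^{w/30}$ nodes.
\end{theorem}

\begin{proof}[Derivation of Theorem \ref{thm.main} from Theorem \ref{thm.lift}]
This reduction is standard; see \cite{GGKS,GKRS}. Take a polynomial-time constructible family of $3$-regular expanders whose consecutive sizes have bounded ratio (see \cite{HLW}). Let $\Gamma$ be a member with $N$ edges. Its Tseitin system has a variable over $\mathbb F_2$ for each edge, and an equation for each vertex $j$, saying that the three variables at $j$ sum to $b_j$. The $b_j$ are chosen to sum to $1$, so the system is inconsistent. Let $\Pi$ be the problem of finding a violated equation.

Ben-Sasson and Wigderson \cite{BW} showed that resolution refutations of this system, written as a $3$-CNF, require width $\Omega(N)$. Atserias and Dalmau \cite{AD} showed that if a $3$-CNF has no refutation of width $w-1\ge3$, then there is a nonempty family of partial assignments of size at most $w$ that has the restriction and extension properties above and falsifies no clause. Hence $\Pi$ has a $w$-strategy with $w=\Omega(N)$.

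Let $m$ be the least integer satisfying \eqref{range}, and introduce an unknown for each position of $E$. For each vertex $j$ and each set $\beta$ consisting of one position from each of the three blocks at $j$, form the equation $(j,\beta)$: the unknowns in $\beta$ sum to $b_j$. There are $\frac23Nm^3$ such equations. Let $f$ take a set of them as input, and return $1$ if it is inconsistent. This function is monotone, and Gaussian elimination computes it.

For a row $x$, let $a^x$ be the set of equations $(j,\beta)$ with $\beta\sub x$. For a column $y$, let $b^y$ be the set of equations that $y$ satisfies. Then $f(a^x)=1$ and $f(b^y)=0$. Given a monotone circuit for $f$, assign to each node $g$ the sets
\[X_g=\{x:g(a^x)=1\},\qquad Y_g=\{y:g(b^y)=0\}.\]
The output gate gets all rows and columns, and the covering condition holds at both kinds of gate. At the input $(j,\beta)$, every $\Ind(x,y)$ violates equation $j$. So the circuit is a rectangle-dag for $\Pi\circ\Ind_m$, and its size is at least $m^{\Omega(N)}\ge2^N$.

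Finally, given $n$, take the largest available $N$ with $\frac23Nm^3\le n$, and pad $f$ with dummy inputs. For large $n$ we have $N\ge n/2^{400\sqrt{\log n\log\log n}}$.
\end{proof}

\noindent\textbf{Notations and Conventions.} We write $\log$ for the binary logarithm and $\ln$ for the natural one. Entropy uses natural logarithms, and $\mu$ always denotes a uniform probability measure. An \textit{$r$-random} subset of $V$ includes each element independently with probability $r$. A probability measure $\nu$ on sets is \textit{$q$-spread} if $\pr_{S\sim\nu}(U\sub S)\le q^{|U|}$ for all $U$. Conditioning such a measure on an event of probability at least $1/a$ makes it $aq$-spread.

A \textit{term} on $V\sub E$ is a function $\tau$ from a subset $\supp\tau$ of $V$ to $\{0,1\}$. Its \textit{width} is $|\supp\tau|$, and $u\in\{0,1\}^V$ \textit{satisfies} $\tau$ if it extends $\tau$. We assume throughout that $N$ is large, and make no effort to improve constants.

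\section{Proof of Theorem \ref{thm.lift}}\label{sec.proof}

We begin with a sketch. Suppose there is a small dag. We walk from its root to a leaf, carrying an assignment $\rho$ from the strategy. At each node we keep a spread family of rows, together with a family of columns that shows every possible pattern on the positions those rows use, apart from a few positions that are fixed according to $\rho$. At a leaf this makes $\rho$ a certificate, which is impossible.

To move to a child, we first show that a typical column of the child lies in a subcube of moderate codimension, once we project to a random set of positions. This codimension can be far larger than $m$, so the rows may be unable to avoid the fixed positions. We must therefore find a row and a subcube which, wherever they meet, have the values that the strategy dictates.

This is the main step, and it is done by iteration. We label each subcube by a sparse set that avoids its fixed positions. There are few labels, so after another projection the label classes are nearly covered by subcubes of much smaller codimension. When the codimension is tiny, a row can simply avoid the fixed positions. Minimum fragments then carry this solution back through the levels.

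Sections \ref{sub.frag} and \ref{sub.cube} treat rows and columns respectively. Section \ref{sub.iter} contains the iteration, and Section \ref{sub.walk} the walk. Fix a $w$-strategy $\cA$, and set
\begin{equation}\label{params}
\gl=\log N,\qquad p=\frac1{400\gl},\qquad k=\lfloor w/3\rfloor,\qquad K=800\gl k .
\end{equation}
Thus $2\gl^2\le k\le N$. By \eqref{range}, $|E|\le N^2$, and every fixed power of $\gl$ is $m^{o(1)}$.

\subsection{Minimum fragments}\label{sub.frag}
In this subsection $V\sub E$, and $\cH$ is a family of subsets of $V$, each of size at most $N$. For $S\in\cH$ and a set $W$, an \textit{$(S,W)$-fragment} is a set $T\sub S$ such that $T\cup W$ contains a member of $\cH$. Let $t_\cH(S,W)$ be the least size of such a fragment. If $T$ has this size, then $T=S'\setminus W$ for every $S'\in\cH$ contained in $T\cup W$.

The next lemma is the argument of \cite{PP}, with the tail bound recorded (compare \cite{Bell}). We include the proof because we need this exact form.

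\begin{lemma}\label{lem.frag}
Let $\nu$ be a $q$-spread measure on $\cH$, and let $\gl^3q\le r\le1$. If $S\sim\nu$ and $W$ is an independent $r$-random subset of $V$, then for every integer $t\ge1$,
\[\pr\big(t_\cH(S,W)\ge t\big)\le\gl^{-t}.\]
\end{lemma}

\begin{proof}
Let $R=\lfloor\gl\rfloor+1$ and $r'=r/R$. We may assume that $W$ contains independent $r'$-random sets $W_1,\dots,W_R$. Put $\ell_i=\lfloor N/2^i\rfloor$, so that $\ell_R=0$. Let $\cG_i$ be the family of sets $G\sub V$ with $|G|\le\ell_i$ such that $G\cup W_1\cup\dots\cup W_i$ contains a member of $\cH$.

Start from $T_0=S\in\cG_0$. Given $T_{i-1}\in\cG_{i-1}$, let $T_i$ be a smallest subset of $T_{i-1}$ such that $T_i\cup W_i$ contains a member of $\cG_{i-1}$. Stop if $|T_i|>\ell_i$; otherwise $T_i\in\cG_i$ and we continue. Every $T_i$ is an $(S,W)$-fragment, and $T_R=\emptyset$ if we never stop. So if $t_\cH(S,W)\ge t$, we stop at some step $i$ with $|T_i|=j$, where $j\ge t$ and $\ell_i<j\le\ell_{i-1}$.

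Fix such $i$ and $j$, and condition on $W_1,\dots,W_{i-1}$. Count the $j$-sets $T$ that are inclusion-minimal subject to $T\cup W_i$ containing a member of $\cG_{i-1}$. Such a $T$ is disjoint from $W_i$, and lies in \textit{every} member of $\cG_{i-1}$ inside $Z:=W_i\cup T$. Thus each $Z$ arises from at most $\binom{\ell_{i-1}}j\le4^j$ pairs $(W_i,T)$. Also $\pr(W_i=Z\setminus T)\le (r')^{-j}\,\pr(W_i=Z)$. Summing over $Z$, the expected number of these sets $T$ is at most $(4/r')^j$.

Each of them lies in $S$ with probability at most $q^j$, by independence. So we stop at step $i$ with $|T_i|=j$ with probability at most $(4q/r')^j\le(8/\gl^2)^j$. Since $j$ determines $i$, summing over $j\ge t$ proves the lemma.
\end{proof}

We also need to pass back from probabilities to spread measures.

\begin{lemma}\label{lem.restore}
Let $a\ge1$ and $b>1$.
\begin{enumerate}[(i)]
\item If an $r$-random set contains a member of $\cH$ with probability at least $1/a$, then there is a random member $S$ of $\cH$ with
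\begin{equation}\label{weak}
\pr(U\sub S)\le a\,r^{|U|}\quad\text{for all }U.
\end{equation}
\item If a random set $S$ satisfies \eqref{weak}, then there is a set $U$ with $b^{|U|}\le a$ and $\pr(U\sub S)>0$ such that, conditioned on $U\sub S$, the law of $S\setminus U$ is $br$-spread.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), condition the random set on containing a member, and let $S$ be such a member. For (ii), take $U$ inclusion-maximal subject to $\pr(U\sub S)\ge(br)^{|U|}$.
\end{proof}

\begin{cor}\label{cor.restrict}
Suppose $\cH$ carries a $q$-spread measure, and $W$ is an $r$-random subset of $V$ with $r\ge\gl^3q$. With probability at least $1-2/\gl$, the members of $\cH$ contained in $W$ carry a $(2\gl^3q/r)$-spread measure.
\end{cor}

\begin{proof}
Let $W'$ be an independent $(\gl^3q/r)$-random set. By Lemma \ref{lem.frag} with $t=1$, the probability that $W\cap W'$ contains no member of $\cH$ is at most $1/\gl$. So, with probability at least $1-2/\gl$, the conditional probability of this given $W$ is at most $1/2$. For such $W$, apply Lemma \ref{lem.restore}(i) with $a=2$.
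\end{proof}

\subsection{Constructing subcubes}\label{sub.cube}
Let $V\sub E$ and $y\in Y\sub\{0,1\}^V$. For $W\sub V$, define $d_Y(y,W)$ to be the least size of a set $I\sub W$ such that
\begin{equation}\label{cube}
\text{every $u\in\{0,1\}^W$ that agrees with $y$ on $I$ extends to a member of $Y$.}
\end{equation}

\begin{lemma}\label{lem.proj}
If $y$ is uniform in $Y$ and $W$ is an independent $p$-random subset of $V$, then
\[\ex\, d_Y(y,W)\le 2\ln\frac1{\mu(Y)}+N^{-2}.\]
\end{lemma}

\begin{proof}
Fix an order on $V$. Given $g:\{0,1\}^V\to[0,\infty)$, a vector $y$, and sets $I\sub W\sub V$, we eliminate the variables of $g$ in order. To eliminate $e$, replace the current function by
\begin{itemize}
\item the arithmetic mean of its two restrictions, if $e\notin W$;
\item their harmonic mean (which is $0$ if either is $0$), if $e\in W\setminus I$;
\item its restriction to the value $y(e)$, if $e\in I$.
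\end{itemize}
Call the final number $G_I$, and let
\[\Phi(g,y,W)=\max_{I\sub W}\,(\ln G_I-|I|).\]

Suppose $G_I>0$, and let $u\in\{0,1\}^W$ agree with $y$ on $I$. Undoing the eliminations one at a time, we find an extension of $u$ at which $g$ is positive. Indeed, a positive arithmetic mean has a positive entry, and a positive harmonic mean has two. For $g=\mathbf 1_Y$ we also have $G_I\le1$, and therefore $d_Y(y,W)\le-\Phi(\mathbf 1_Y,y,W)$.

Let $\theta=N^{-4}$. For a random $y\in\{0,1\}^V$, write $D(y)=|V|\ln2-H(y)$. It suffices to show that, for every $g$ and every random $y$ independent of $W$ with $g(y)>0$ almost surely,
\begin{equation}\label{potential}
\ex\,\Phi(g,y,W)\ge\ex\ln g(y)-2D(y)-|V|\theta .
\end{equation}

We use induction on $|V|$; the case $V=\emptyset$ is an equality. Let $e$ be the first element of $V$, and write $y=(y(e),y')$. Define
\[A=\tfrac12\big(g(0,y')+g(1,y')\big),\qquad g(y)=A\,(1+s).\]
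Then $-1<s\le1$, and changing $y(e)$ changes the sign of $s$. The harmonic mean of $g(0,y')$ and $g(1,y')$ is $A(1-s^2)$. Set
\[\psi=2\ln(1+s/2)-\ln(1+s)=\ln\Big(1+\frac{s^2}{4+4s}\Big)\ge\frac{s^2}9 .\]
For fixed $y'$, the two values of $(1+s/2)/2$ form a probability distribution on $\{0,1\}$. Gibbs' inequality thus gives
\[D(y)-D(y')=\ln2-H(y(e)\mid y')\ge\ex\ln(1+s/2).\]
Writing $Q=\ex\ln A-2D(y')$, we obtain
\begin{equation}\label{gain}
\ex\ln g(y)-2D(y)\le Q-\ex\psi .
\end{equation}

Given $e\notin W$, the induction hypothesis shows that $\ex\Phi\ge Q-(|V|-1)\theta$.

Now condition on $e\in W$. Define a label $\Lambda$ by $\Lambda=*$ if $|s|\le1/2$, and $\Lambda=y(e)$ otherwise. When $\Lambda=*$ we use the harmonic mean, and otherwise we put $e$ in $I$. For each value of $\Lambda$, apply the induction hypothesis to the resulting function and to the conditional law of $y'$. The average of $D$ over these conditional laws is at most $D(y')+H(\Lambda)$. Hence
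\[\ex\Phi\ge Q+\ex\eta-2H(\Lambda)-(|V|-1)\theta,\qquad
\eta:=\begin{cases}\ln(1-s^2)&\text{if }\Lambda=*,\\ \ln(1+s)-1&\text{otherwise.}\end{cases}\]

If $\Lambda=*$, then $\eta\ge-4s^2/3\ge-12\psi$. Otherwise $\psi\ge1/36$, and $\eta\ge-2\ln2-\psi-1\ge-90\psi$. Comparing the law of $\Lambda$ with $(1-2\theta,\theta,\theta)$ gives
\[H(\Lambda)\le\pr(\Lambda\ne*)\ln(1/\theta)+4\theta\le100\gl\,\ex\psi+4\theta .\]
Averaging the two cases,
\[\ex\Phi\ge Q-(|V|-1)\theta-p\big((90+200\gl)\,\ex\psi+8\theta\big)\ge Q-\ex\psi-|V|\theta .\]
With \eqref{gain}, this proves \eqref{potential}.
\end{proof}

\subsection{Iteration}\label{sub.iter}
For a partial assignment $\rho$ and a position $e$ in the $i$th block, write $\rho(e)$ for $\rho(i)$. To \textit{query} a set $T$ of positions is to extend $\rho\in\cA$, within $\cA$, to the blocks that meet $T$. This is possible whenever $|\rho|+|T|\le w$, and we have no control over the new values.

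Let $\xi\sub E$ and let $\tau$ be a term. We say that $(\xi,\tau)$ \textit{agrees with} $\rho$ if $\rho(e)$ is defined and equal to $\tau(e)$ for every $e\in\xi\cap\supp\tau$. The following lemma is the heart of the proof.

\begin{lemma}\label{lem.key}
Let $V\sub E$. Let $\cH$ be a family of subsets of $V$, each with at most one position in each block, that carries an $m^{-1/5}$-spread measure. Let $\cT$ be a family of terms on $V$ of width at most $K$, such that at least half of the points of $\{0,1\}^V$ satisfy some term of $\cT$.

Then every $\rho\in\cA$ with $|\rho|\le k$ has an extension $\rho'\in\cA$, with $|\rho'|\le2k$, such that some $(\xi,\tau)\in\cH\times\cT$ agrees with $\rho'$.
\end{lemma}

\begin{proof}
Set
\[\delta=m^{-1/20},\qquad L=\Big\lceil\frac{60\gl}{\log m}\Big\rceil,\qquad K_j=\max\{Km^{-j/30},\gl^6\},\qquad M_j=\big\lceil3\gl K_je^{2\delta K_j}\big\rceil .\]
Then $K_L=\gl^6$ and $\ln M_j\le2\delta K_j+\gl$. From \eqref{range} we get $L\le61\gl/\log m\le\sqrt\gl$, and
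\begin{equation}\label{loss}
p^{-L}\le2^{2L\log\gl}\le m^{1/50}.
\end{equation}

Let $V_0=V$, and let $V_{j+1}$ be a $p$-random subset of $V_j$. Independently of these sets, let $\cW_j$ (for $0\le j<L$) be a list of $M_j$ independent $\delta$-random subsets of $E$. In Steps 1--3 we show that certain properties hold with probability $1-o(1)$.

\medskip\noindent\textit{Step 1: the lists.} A set of at most $K_j$ positions is disjoint from a $\delta$-random set with probability at least $e^{-2\delta K_j}$. There are at most $e^{2\gl K_j}$ such sets. So, with probability at least $1-Le^{-\gl}$, for every $j<L$,
\begin{equation}\label{avoid}
\text{every set of at most $K_j$ positions is disjoint from some member of $\cW_j$.}
\end{equation}

\medskip\noindent\textit{Step 2: the terms.} Fix lists satisfying \eqref{avoid}. Starting from $\cT_0=\cT$, we construct families $\cT_j$ of terms on $V_j$, of width at most $K_j$. At least a $(1/2-j\gl^{-2})$-fraction of $\{0,1\}^{V_j}$ will satisfy some term of $\cT_j$.

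Given $\cT_j$, colour each point $u$ that satisfies a term of $\cT_j$. Its colour is a member of $\cW_j$ disjoint from the support of one such term. Let $Y(u)$ be the colour class of $u$. At least a quarter of all points are coloured, so for a uniformly random coloured point $u$,
\[\ex\ln\big(1/\mu(Y(u))\big)\le\ln M_j+\ln4 .\]
Applying Lemma \ref{lem.proj} to each class gives
\[\ex\,d_{Y(u)}(u,V_{j+1})\le4\delta K_j+2\gl+4\le\gl^{-4}K_{j+1}.\]
By Markov's inequality, with probability at least $1-\gl^{-2}$ over $V_{j+1}$, all but a $\gl^{-2}$-fraction of the coloured points have $d_{Y(u)}(u,V_{j+1})\le K_{j+1}$. For each of these points take a smallest set $I$ as in \eqref{cube}, and put the term $u|_I$ in $\cT_{j+1}$.

The restriction of $u$ to $V_{j+1}$ satisfies this term, so the required fraction of points is covered. Moreover, each $\tau\in\cT_{j+1}$ has an associated set $W(\tau)\in\cW_j$ such that
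\begin{equation}\label{lift}
\begin{gathered}
\text{every point of $\{0,1\}^{V_{j+1}}$ satisfying $\tau$ extends to a point of $\{0,1\}^{V_j}$}\\
\text{that satisfies some $\tau'\in\cT_j$ with $W(\tau)\cap\supp\tau'=\emptyset$.}
\end{gathered}
\end{equation}
The whole construction succeeds with probability at least $1-L\gl^{-2}$, and then $\cT_L\neq\emptyset$.

\medskip\noindent\textit{Step 3: the rows.} The set $V_L$ is a $p^L$-random subset of $V$. By Corollary \ref{cor.restrict} and \eqref{loss}, with probability $1-o(1)$ the family $\cH_0=\{\xi\in\cH:\xi\sub V_L\}$ carries an $m^{-1/6}$-spread measure $\nu$. Choose $\nu$ as a function of $V_L$ alone, so that it is independent of the lists. Put $t_j=\lceil\ln M_j\rceil+3$, and define
\[\cH_{j+1}=\{\xi\in\cH_j:\ t_{\cH_j}(\xi,W)<t_j\text{ for all }W\in\cW_j\}.\]

Condition on $V_L$ and $\cW_0,\dots,\cW_{j-1}$, and suppose $\nu(\cH_j)\ge1/2$. Lemma \ref{lem.frag} applies to $\nu$ conditioned on $\cH_j$, with $r=\delta$. It gives
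\[\ex\,\nu(\cH_j\setminus\cH_{j+1})\le M_j\gl^{-t_j}\le\gl^{-3}.\]
So the total mass removed, up to the first time that less than $1/2$ remains, has expectation at most $L\gl^{-3}$. Hence $\nu(\cH_L)\ge1/2$ with probability $1-o(1)$.

\medskip\noindent\textit{Step 4: returning through the levels.} Fix an outcome for which Steps 1--3 all succeed. For $j=L,L-1,\dots,0$ we find a pair in $\cH_j\times\cT_j$ that agrees with the current assignment, extending that assignment as we go.

For $j=L$, take any $\tau\in\cT_L$. The sets meeting $\supp\tau$ have $\nu$-measure at most $\gl^6m^{-1/6}<1/2$. So some $\xi\in\cH_L$ is disjoint from $\supp\tau$, and $(\xi,\tau)$ agrees with $\rho$.

Now suppose $(\xi,\tau)\in\cH_{j+1}\times\cT_{j+1}$ agrees with the current assignment, and let $W=W(\tau)$. By the definition of $\cH_{j+1}$, there are $T\sub\xi$ and $\xi'\in\cH_j$ with
\[|T|<t_j\qquad\text{and}\qquad\xi'\sub T\cup W .\]
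Query $T$, and call the resulting assignment $\tilde\rho$.

The crucial point is that $T$ lies inside $\xi$. Thus $T\sub V_{j+1}$, and $\tau$ coincides with $\tilde\rho$ on $T\cap\supp\tau$. So some point of $\{0,1\}^{V_{j+1}}$ satisfies $\tau$ and coincides with $\tilde\rho$ on all of $T$. By \eqref{lift}, it extends to a point satisfying a term $\tau'\in\cT_j$ whose support avoids $W$. Then $\xi'\cap\supp\tau'\sub T$, and on this set $\tau'$ coincides with $\tilde\rho$. Therefore $(\xi',\tau')$ agrees with $\tilde\rho$.

The total number of variables queried is at most
\[\sum_{j<L}t_j\le4\delta K+L(\gl+5)\le k/2+\gl^2\le k .\]
So all the queries are permitted, and the pair reached at $j=0$ is the one we want.
\end{proof}

\begin{remark}
Each level shrinks the width by a power of $m$, but thins the positions by only a factor $O(\log N)$. The lower bound in \eqref{range} comes from balancing these two effects in \eqref{loss}. It is the reason Theorem \ref{thm.main} stops short of $2^{\Omega(n)}$.
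\end{remark}

\subsection{From the root to a leaf}\label{sub.walk}
Let $\sigma=m^{-1/4}$. Define $r$ by $(1-r)^2=1-p$, so that $r\ge p/2$. We first isolate the rows and columns from which the structure described at the start of this section can be rebuilt.

Let $X$ be a set of rows and $x\in X$. A set $B\sub E$ \textit{serves $x$ in $X$} if the following holds for every $I\sub E$ with $|I|\le2K$:
\begin{quote}
there are $T\sub x$ and $U\sub B\setminus I$ with $|T|+|U|\le k$, and a $2\sigma$-spread measure on sets $\xi\sub B\setminus I$, such that for each of these $\xi$ the union $T\cup U\cup\xi$ is disjoint and belongs to $X$.
\end{quote}
Call $x$ \textit{good for $X$} if an $r$-random subset of $E$ serves it with probability at least $0.99$.

Let $Y$ be a set of columns, $y\in Y$, and $\alpha\sub E$. A set $W\sub E$ \textit{serves $(y,\alpha)$ in $Y$} if there is $I\sub W$ with $|I|\le K$ such that every $u\in\{0,1\}^{W\cup\alpha}$ agreeing with $y$ on $I\cup\alpha$ extends to a member of $Y$. Call $y$ \textit{good for $Y$} if, for each $\alpha$ with $|\alpha|\le k$, a $p$-random subset of $E$ serves $(y,\alpha)$ with probability at least $0.99$.

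Serving and goodness are preserved when $X$ or $Y$ is enlarged.

\begin{lemma}\label{lem.good}
For any $X$, the rows of $X$ that are not good for $X$ have uniform measure at most $m^{-k/8}$. The same holds for the columns of any $Y$.
\end{lemma}

\begin{proof}
For rows, it is enough to show that any $X$ with $\mu(X)\ge m^{-k/8}$ contains a row good for $X$, since this can then be applied to the set of rows that are not good.

A uniform row of $X$ satisfies \eqref{weak} with $m^{k/8}$ and $1/m$ in place of $a$ and $r$. Lemma \ref{lem.restore}(ii), with $b=\sqrt m$, gives a set $T_0$ with $|T_0|\le k/4$ such that $\cH=\{x\setminus T_0:T_0\sub x\in X\}$ carries an $m^{-1/2}$-spread measure.

Let $B$ be $r$-random, let $W$ be independently $\sigma$-random, and put $t=\lceil4\sigma K\rceil$. Since $r\sigma\ge\gl^3m^{-1/2}$, Lemma \ref{lem.frag} provides an $S\in\cH$ with $\pr(t_\cH(S,B\cap W)\ge t)\le\gl^{-t}$. So with probability at least $0.99$, the set $B$ satisfies
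\begin{equation}\label{typical}
\pr_W\big(t_\cH(S,B\cap W)\ge t\big)\le100\gl^{-t}\le e^{-t}/2 .
\end{equation}
We claim that every such $B$ serves $x=T_0\cup S$.

Let $|I|\le2K$. Then $\pr(W\cap I=\emptyset)\ge e^{-4\sigma K}\ge e^{-t}$. By \eqref{typical}, with probability at least $e^{-t}/2$ the set $W$ avoids $I$ and a minimum $(S,B\cap W)$-fragment has size less than $t$. There are at most $(N+1)^t$ possible fragments. So there is $T_1\sub S$ with $|T_1|<t$ such that $W$ contains a member of
\[\{S'\setminus T_1:\ T_1\sub S'\in\cH,\ S'\setminus T_1\sub B\setminus I\}\]
with probability at least $2^{-2\gl t}$.

Apply both parts of Lemma \ref{lem.restore} to this family, with $b=2$. We obtain a set $U\sub B\setminus I$ with $|U|\le2\gl t$, and the required $2\sigma$-spread measure for $T=T_0\cup T_1$. Finally,
\[|T|+|U|\le k/4+3\gl(4\sigma K+1)\le k .\]

For columns, fix $\alpha$ with $|\alpha|\le k$ and $a\in\{0,1\}^\alpha$. Let $Y'$ consist of those $y\in Y$ that extend $a$ and for which $(y,\alpha)$ is served with probability less than $0.99$. Regard $Y'$ as a subset of $\{0,1\}^{E\setminus\alpha}$.

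Suppose its measure there is at least $2^{-4\gl k}$. By Lemma \ref{lem.proj}, some $y\in Y'$ has $\ex_W\,d_{Y'}(y,W\setminus\alpha)\le8\gl k=K/100$. Markov's inequality then contradicts $y\in Y'$. Summing over $a$ and $\alpha$, the columns that are not good have measure at most
\[(N^2+1)^k\,2^{-4\gl k}\le N^{-k}\le m^{-k/8}.\qedhere\]
\end{proof}

Now suppose that there is a rectangle-dag with fewer than $m^{w/30}$ nodes. Add a new root whose only child is the old root. The number of nodes is still at most $m^{k/8}/4$.

Process the nodes in an order that puts children before parents. On reaching $v$, let $X_v^*$ and $Y_v^*$ be the sets of rows of $X_v$ and columns of $Y_v$ that have not yet been discarded. Then discard the members of $X_v^*$ that are not good for $X_v^*$, and likewise for $Y_v^*$. For every child $c$ of a node $v$, we then have:
\begin{equation}\label{inherit}
\begin{gathered}
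\text{each row in $X_v^*\cap X_c$ lies in $X_c^*$ and is good for it;}\\
\text{each column in $Y_v^*\cap Y_c$ lies in $Y_c^*$ and is good for it.}
\end{gathered}
\end{equation}
By Lemma \ref{lem.good}, the two starred sets at the root have measure at least $3/4$.

A \textit{frame} at $v$ is a quadruple $(\rho,\alpha,V,\nu)$ with the following properties.
\begin{enumerate}[(F1)]
\item $\rho\in\cA$ and $|\rho|\le k$. The set $\alpha$ consists of one position from each block assigned by $\rho$, and $V\sub E\setminus\alpha$.
\item $\nu$ is a $2\sigma$-spread measure on sets $\xi\sub V$ with $\alpha\cup\xi\in X_v^*$.
\item At least $3/4$ of the points $u\in\{0,1\}^V$ extend to a column of $Y_v^*$ that coincides with $\rho$ on $\alpha$.
\end{enumerate}
The frame is \textit{full} if every $u$ has an extension as in (F3). The root has a frame: take $\rho$ and $\alpha$ empty, $V=E$, and $\nu$ uniform on its starred rows.

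\begin{prop}\label{prop.step}
If a node $v$ has a frame and is not a leaf, then one of its children has a full frame.
\end{prop}

\begin{proof}
Let $(\rho,\alpha,V,\nu)$ be the frame. We first choose a set $\cC$ of children and a family $\cH$ with $\nu(\cH)\ge1/3$ such that
\[Y_v\sub\bigcup_{c\in\cC}Y_c,\qquad\text{and}\qquad\alpha\cup\xi\in X_v^*\cap X_c\ \text{ for all $\xi\in\cH$, $c\in\cC$}.\]
To do this, classify the rows $\alpha\cup\xi$ by the set of children $c$ for which they lie in $X_c$. There are at most three classes, and we take the heaviest. Any row in this class shows, by the covering condition, that $Y_v\sub\bigcup_{c\in\cC}Y_c$.

For each point $u$ counted in (F3), fix an extension $y(u)$ as described there, and a child $c(u)\in\cC$ with $y(u)\in Y_{c(u)}$. By \eqref{inherit}, all the rows and columns just selected are good at the relevant children.

Let $A$ and $B$ be independent $r$-random subsets of $E$, so that $W=A\cup B$ is $p$-random. Let $\cH'$ be the family of $\xi\in\cH$ such that $B$ serves $\alpha\cup\xi$ in $X_c^*$ for every $c\in\cC$. Consider the following three events.
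\begin{enumerate}[(a)]
\item $\nu(\cH')\ge1/4$. Since $\ex\,\nu(\cH\setminus\cH')\le0.02$, this fails with probability at most $0.24$.
\item The members of $\cH'$ contained in $A$ carry an $m^{-1/5}$-spread measure. Given any $B$ satisfying (a), the family $\cH'$ carries an $8\sigma$-spread measure. By Corollary \ref{cor.restrict}, (b) then fails with probability at most $2/\gl$.
\item For at least half of all $u\in\{0,1\}^V$, the column $y(u)$ is defined and $W$ serves $(y(u),\alpha)$ in $Y^*_{c(u)}$. By Markov's inequality, this fails with probability at most $0.04$.
\end{enumerate}
Fix $A$ and $B$ for which all three hold.

For each $u$ as in (c), let $I(u)$ be the set witnessing that $W$ serves $(y(u),\alpha)$, and let $\tau(u)$ be the restriction of $u$ to $I(u)\cap V$. Apply Lemma \ref{lem.key} to these terms and to the family in (b). It gives an extension $\rho'\in\cA$ of $\rho$ with $|\rho'|\le2k$, a set $\xi\in\cH'$ with $\xi\sub A$, and a point $u$, such that $(\xi,\tau(u))$ agrees with $\rho'$.

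Write $y=y(u)$, $c=c(u)$, $I=I(u)$ and $x=\alpha\cup\xi$. The column $y$ coincides with $\rho$ on $\alpha$, and with $\tau(u)$ on $\xi\cap I$. So
\begin{equation}\label{match}
y(e)=\rho'(e)\quad\text{for all }e\in x\cap(I\cup\alpha).
\end{equation}

The set $B$ serves $x$ in $X_c^*$. Use this with the set $I\cup\alpha$, which has size at most $2K$. We obtain $T\sub x$, a set $U\sub B\setminus(I\cup\alpha)$, and a $2\sigma$-spread measure $\hat\nu$. Put
\[\hat\alpha=T\cup U,\qquad\hat V=B\setminus(I\cup\alpha\cup\hat\alpha).\]
Query $\hat\alpha$, starting from $\rho'$; this is permitted because $|\rho'|+|\hat\alpha|\le3k\le w$. Let $\hat\rho$ be the restriction of the result to the blocks meeting $\hat\alpha$. Then $(\hat\rho,\hat\alpha,\hat V,\hat\nu)$ satisfies (F1) and (F2) at $c$.

It remains to check fullness. Let $\hat u\in\{0,1\}^{\hat V}$. Since $T\sub\alpha\cup A$ and $U\sub B$, we have $\hat\alpha\sub W\cup\alpha$. Choose a vector in $\{0,1\}^{W\cup\alpha}$ that equals $y$ on $I\cup\alpha$, equals $\hat\rho$ on $\hat\alpha$, and equals $\hat u$ on $\hat V$. These requirements overlap only on $T\cap(I\cup\alpha)$, where they are consistent by \eqref{match}. By the choice of $I$, the vector extends to a member of $Y_c^*$.
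\end{proof}

Starting at the root and applying Proposition \ref{prop.step} repeatedly, we reach a leaf $v$ with a full frame $(\rho,\alpha,V,\nu)$. Fix $\xi$ in the support of $\nu$, and let $x=\alpha\cup\xi\in X_v$. By fullness, every $z\in\{0,1\}^N$ extending $\rho$ equals $\Ind(x,y)$ for some $y\in Y_v$. Since $v$ is a leaf, all these $z$ have a common solution. Thus $\rho\in\cA$ is a certificate, a contradiction. This proves Theorem \ref{thm.lift}. \qed

\end{document}
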